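\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\ms}{\mathcal{S}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Translation invariance of stationary ballistic deposition]{Stationary ballistic deposition is translation invariant and rough in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee showed that ballistic deposition on $\zz^d$, viewed from the top of the column at the origin, has a stationary distribution with integrable heights. This article studies all such distributions. The main result is that in every dimension, each of them has a translation invariant gradient, and the extremal ones are exactly those whose gradient is ergodic. In particular, none of them contains a standing shock. In dimension one, it follows that such a distribution is determined by the law of its slope. The proof rests on a fluctuation estimate that holds in every dimension and for every initial surface: the height at time $t$ takes any given value with probability at most $Ct^{-\kappa}$. As further consequences, every stationary surface is polynomially rough, and a surface grown from Lipschitz data becomes locally homogeneous in space and time at a polynomial rate.
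\end{abstract}

\maketitle

\section{Introduction}
\subsection{The model}
Ballistic deposition, which goes back to Vold~\cite{vold}, describes the growth of a pile of sticky blocks. A \emph{surface} is a function $f:\zz^d\to\zz$. The sites of $\zz^d$ carry independent Poisson clocks of rate one. A ring at site $x$ and time $t$ changes the height at $x$, and no other height, according to the rule
\[
h(t,x)=\max\Bigl\{h(t-,x)+1,\ \max_{y\sim x}h(t-,y)\Bigr\}.
\]
Here $y\sim x$ means $|y-x|=1$, and $|\cdot|$ is the $\ell^1$ norm. We write $h_f$ for the process started from $f$. Random initial surfaces are always independent of the clocks.

The recentered surface $w(t,x):=h(t,x)-h(t,0)$ is a Markov process on the set of surfaces $g$ with $g(0)=0$. Its invariant probability measures will be called \emph{stationary measures}. The lattice acts on its state space by
\[
\theta_zg(x):=g(x+z)-g(z),
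\]
which is the usual shift of the gradient of $g$. The words \emph{translation invariant} and \emph{ergodic} refer to this action. A measure is \emph{integrable} if $g(x)$ has a finite first moment for each $x$. A stationary measure is \emph{extremal} if it is not the average of two different stationary measures.

Chatterjee~\cite{chatterjee} constructed an integrable stationary measure by averaging the process started from a flat surface. That measure inherits translation invariance from its initial condition. He asked whether there are other stationary measures, how quickly stationarity is approached, and how fast $|g(x)|$ grows under a stationary measure.

\subsection{Results}
A homogeneous dynamics can have inhomogeneous stationary states. The standard examples are the blocking measures of the asymmetric exclusion process~\cite{liggett}, whose height functions have a corner that stays near the origin forever. For a surface over $\zz^d$ one can imagine many more, such as valleys, cones, isolated steps and periodic staircases. Our main result excludes all of them.

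\begin{thm}\label{mainthm}
For every $d\ge1$, every integrable stationary measure is translation invariant. Such a measure is extremal if and only if it is ergodic.
\end{thm}

By the ergodic theorem, an extremal integrable stationary measure therefore has a deterministic slope $\rho\in\mathbb R^d$, in the sense that $\ee|g(x)-\rho\cdot x|=o(|x|)$.

The next result is a quantitative version for a surface that is not in equilibrium. Let $\nu^R_{t,x}$ be the law of $(h_f(t,x+y)-h_f(t,x))_{|y|\le R}$.

\begin{thm}\label{localthm}
There is an $a=a(d)>0$ with the following property. Suppose that $|f(x)-f(y)|\le A|x-y|$ for all $x,y$. If $2\le t\le t'\le t+t^a$, $|x-x'|\le t^a$ and $R\le t^a$, then
\[
\|\nu^R_{t,x}-\nu^R_{t',x'}\|_{\mathrm{TV}}\le C(d,A)\,t^{-a}.
\]
\end{thm}

Since $w$ has the Feller property~\cite{chatterjee}, every weak limit point of the law of $w(t,\cdot)$ as $t\to\infty$ is then stationary and translation invariant. No averaging over time is needed.

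Both theorems depend on the fact that the surface is rough in every dimension.

\begin{thm}\label{roughthm}
There are $\kappa>0$ and $C$, depending only on $d$, such that for every initial surface $f$, every $t\ge1$, all sites $x\ne y$ and every integer $k$,
\begin{align}
\pp(h_f(t,x)=k)&\le Ct^{-\kappa},\label{rough1}\\
\pp(h_f(t,x)-h_f(t,y)=k)&\le C\min\{t,|x-y|\}^{-\kappa}.\label{rough2}
\end{align}
\end{thm}

Thus the fluctuations of $h_f(t,x)$ are at least of order $t^\kappa$. Moreover, if $g$ is drawn from any stationary measure, integrable or not, then \eqref{rough2} gives
\[
\pp(|g(x)|\le L)\le C(2L+1)|x|^{-\kappa}.
\]
So the growth and roughness exponents of ballistic deposition, if they exist, are positive in all dimensions.

Roughness enters the proof of Theorem \ref{mainthm} through the following synchronization property. Two surfaces that are driven by the same clocks, and are not too far apart, have the same gradient with high probability.

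\begin{thm}\label{syncthm}
Let $(f,f')$ be a random pair of surfaces, and let $h=h_f$ and $h'=h_{f'}$ use the same clocks. Take any $t,L\ge1$ and any sites $x,y$. Let $W$ be the difference between the largest and the smallest of $h(t,x)$, $h(t,y)$, $h'(t,x)$ and $h'(t,y)$. Then, with $\kappa$ as above and $C=C(d)$,
\[
\pp\bigl(h(t,x)-h(t,y)\ne h'(t,x)-h'(t,y),\ W\le L\bigr)\le CLt^{-\kappa}.
\]
\end{thm}

\subsection{Review of the literature}
Sepp\"al\"ainen~\cite{seppalainen} proved the law of large numbers for ballistic deposition. For a flat initial surface and $d=1$, Penrose~\cite{penrose} proved that the variance of the height is at least of order $\log t$. Sudijono~\cite{sudijono} recently obtained an upper bound of order $t$ in all dimensions, and reports Penrose's estimate as the only known lower bound. Logarithmic lower bounds are also classical for planar first-passage percolation~\cite{newmanpiza}.

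Whether growth models of this kind remain polynomially rough in high dimensions is the question of the upper critical dimension of the Kardar--Parisi--Zhang (KPZ) class. A finite upper critical dimension was predicted in~\cite{lassig}. For evidence in the other direction, see the simulations of ballistic deposition in~\cite{alves} and the physical arguments in~\cite{lapas}.

The closest precedents for Theorem \ref{mainthm} concern one-dimensional models with explicit equilibria. For the KPZ equation, Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{jrs} reduced the classification of stationary measures to the exclusion of V-shaped ones. Dunlap and Sorensen excluded these for the KPZ equation~\cite{ds1} and the KPZ fixed point~\cite{ds2}, by showing that the position of a shock is not tight. We do not know of an earlier result of this type for a KPZ growth model with unknown equilibria, or in dimension $d\ge2$.

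Several ideas in the proofs have earlier relatives. The representation of heights by paths is taken from~\cite{seppalainen,penrose}. Restoring a symmetry through a deformation of small cost is in the spirit of Mermin and Wagner~\cite{mw}. Perturbing the weights on a geodesic to force coalescence was used in the plane by Dembin, Elboim and Peled~\cite{dep}. The observation that a logarithmically bounded entropy has bounded increments at many scales is used for random walks in~\cite{bdky}. Log-concavity of the marginals of a height function, as in Lemma \ref{concavelmm}, appears in~\cite{sheffield}. The heuristic behind Lemma \ref{keylmm} was suggested by the work of Brunet and Derrida~\cite{bd} on fronts with a limited population.

\subsection{The question of uniqueness}
The slope is conserved by the dynamics, so the most one can hope for is uniqueness for a given slope. In dimension one, this follows from Theorem \ref{mainthm} and a coupling argument of the kind used by Liggett~\cite{liggett}.

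\begin{thm}\label{onedthm}
Let $d=1$. If $g$ is drawn from an integrable stationary measure, then $\rho:=\lim_{|x|\to\infty}g(x)/x$ exists almost surely. Two integrable stationary measures that give the same law to $\rho$ are equal.
\end{thm}

In particular, the extremal integrable stationary measures are labeled by their slopes, with at most one measure for each slope. No spatial homogeneity is assumed here.

\subsection{Other open questions}
The results above fall short of a complete description of the stationary measures. The following questions are not settled in this article.
\begin{enumerate}
\item Does the slope determine an ergodic stationary measure when $d\ge2$?
\item Which slopes occur? This includes the conjecture of~\cite{chatterjee} that there is more than one stationary measure.
\item Can integrability be dropped from Theorem \ref{mainthm}?
\item What is the best value of $\kappa$? The KPZ prediction for $d=1$ is $1/3$, and the value given by our proof is far smaller.
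\end{enumerate}

The remaining sections contain the proofs. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line.

\section{Proof of Theorem \ref{mainthm}}\label{mainsec}
This section and the next use Theorem \ref{syncthm}, which is proved in Section \ref{roughsec}. That proof needs only the path representation and the bound \eqref{chain}, which we now recall.

A \emph{backward path} from $(t,x)$ starts at $x$ at time $t$ and runs backward in time. When it meets a ring at its current site, it either stays and scores $1$, or moves to a neighbor and scores $0$. At other times it does not move. Induction on the rings gives
\begin{equation}\label{paths}
h_f(t,x)=\max\bigl\{\text{score}+f(\text{position at time }0)\bigr\},
\end{equation}
where the maximum is over backward paths from $(t,x)$. Heights are nondecreasing functions of time, of $f$, and of the set of rings.

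The rings met by a backward path form a \emph{chain}, that is, a sequence of rings $(t_i,x_i)$ with $t\ge t_1>t_2>\cdots$, $x_1=x$ and $|x_{i+1}-x_i|\le1$. The expected number of chains of length $k$ in the time interval $(t-u,t]$ is at most $((2d+1)u)^k/k!$. So the length $N(u)$ of the longest such chain satisfies
\begin{equation}\label{chain}
\pp(N(u)\ge k)\le e^{3(2d+1)u-k}.
\end{equation}
This bounds the score and the displacement of every backward path. It also shows that the maximum in \eqref{paths} is over a finite set.

Let
\[
j(t,x):=\max\Bigl\{1,\ \max_{y\sim x}\bigl(h(t,y)-h(t,x)\bigr)\Bigr\}
\]
be the growth that a ring at $(t,x)$ would cause. By the compensation formula,
\begin{equation}\label{comp}
m(t,x):=\ee(h_f(t,x)-f(x))=\int_0^t\ee j(u,x)\,du.
\end{equation}

Fix a unit vector $v\in\zz^d$, and write $h=h_f$. For $s\le t$, let $h^s$ be the process that starts at time $s$ from the translated surface $h(s,\cdot+v)$ and then uses the original clocks. Since the clocks after time $s$ are independent of the past and have a translation invariant law,
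\begin{equation}\label{samelaw}
h^s(t,\cdot)\ \text{ has the same law as }\ h(t,\cdot+v).
\end{equation}
The following lemma says that a translation at a suitable time has little effect on the final height.

\begin{lmm}\label{shiftlmm}
Let $t>0$. Suppose that $\ee j(u,z)\le r$ for all $u\le t+1$ and $z\in\{x,x+v\}$. Then there is an $s\le t/2$ such that $\ee|h^s(t,x)-h(t,x)|\le4r$.
\end{lmm}
\begin{proof}
Let $D_{s,y}(z)\ge0$ be the increase in $h(t,z)$ caused by one extra ring at $(s,y)$, and let $D_s(z):=\sum_yD_{s,y}(z)$. We claim that
\begin{equation}\label{sumrule}
\int_0^t\ee D_s(z)\,ds\le rt\qquad\text{for }z\in\{x,x+v\}.
\end{equation}
Add independent rings at rate $\ve\le1/t$ at every site. In law, this is the same as running the process until time $(1+\ve)t$. By \eqref{comp}, the expected height at $z$ increases by at most $\ve rt$. For a lower bound, keep only the extra rings in a finite set $\Lambda$, and restrict to the event that there is exactly one of them. This gives
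\[
\ve e^{-\ve t|\Lambda|}\int_0^t\sum_{y\in\Lambda}\ee D_{s,y}(z)\,ds\le\ve rt.
\]
Divide by $\ve$, send $\ve\to0$, and let $\Lambda$ increase to $\zz^d$ to get \eqref{sumrule}.

Let $S(y)$ be the best score of a backward path from $(t,x)$ to $(s,y)$. Then
\[
h(t,x)=\max_y\bigl(S(y)+h(s,y)\bigr),\qquad h^s(t,x)=\max_y\bigl(S(y)+h(s,y+v)\bigr).
\]
An extra ring at $(s,y)$ raises the height at $y$ to at least $h(s,y+v)$. Taking $y$ to be a maximizer in the second formula, we get
\[
h^s(t,x)-h(t,x)\le D_s(x).
\]
Since $h(s,y)=h^s(s,y-v)$, the same argument bounds $h(t,x)-h^s(t,x)$ by the analogue of $D_s(x)$ for the process $h^s$. As in \eqref{samelaw}, this analogue has the law of $D_s(x+v)$. Therefore \eqref{sumrule} gives
\[
\int_0^t\ee|h^s(t,x)-h(t,x)|\,ds\le2rt,
\]
which implies the lemma.
\end{proof}

Let $\mu$ be an integrable stationary measure, and draw $f$ from $\mu$. For each $z$, the number $r_z:=\ee j(u,z)$ is finite and does not depend on $u$. Given $t\ge2$, choose $s$ by Lemma \ref{shiftlmm} with $x=0$ and $r=\max\{r_0,r_v\}$. Fix a site $y$, and let $W$ be the range of the four heights $h(t,0)$, $h(t,y)$, $h^s(t,0)$ and $h^s(t,y)$. By stationarity and \eqref{samelaw},
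\[
\ee W\le4r+\ee|f(y)|+\ee|\theta_vf(y)|.
\]
The right side does not depend on $t$. Apply Theorem \ref{syncthm} on the time interval $[s,t]$, with initial surfaces $h(s,\cdot)$ and $h(s,\cdot+v)$, and with $L=t^{\kappa/2}$. Together with Markov's inequality, this shows that
\[
\pp\bigl(h(t,y)-h(t,0)\ne h^s(t,y)-h^s(t,0)\bigr)\to0\qquad\text{as }t\to\infty.
\]
The recentered surfaces $h(t,\cdot)-h(t,0)$ and $h^s(t,\cdot)-h^s(t,0)$ have the laws of $f$ and $\theta_vf$. So $f$ and $\theta_vf$ have the same finite-dimensional distributions. This proves that $\mu$ is translation invariant.

We turn to the second assertion. Suppose that $\mu$ is ergodic and is the average of two stationary measures. Both are bounded by $2\mu$, so they are integrable, and hence translation invariant. By ergodicity, both equal $\mu$. Thus $\mu$ is extremal. The converse is a consequence of the next lemma.

\begin{lmm}
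If $\mu$ is an integrable stationary measure and $A$ is a translation invariant event with $\mu(A)>0$, then $\mu(\,\cdot\mid A)$ is stationary.
\end{lmm}
\begin{proof}
Let $\cp_t$ be the semigroup of $w$. Let $\Pi$ be the conditional expectation, under $\mu$, given the translation invariant $\sigma$-algebra. By the ergodic theorem, $\Pi F$ is the $L^1(\mu)$ limit of the averages of $F\circ\theta_x$ over large boxes.

Let $F$ be a bounded function of finitely many coordinates, and draw $f$ from $\mu$. Given $f$, the variables $F(\theta_xw(t,\cdot))-\cp_tF(\theta_xf)$ are centered. By \eqref{chain}, the conditional covariance of the variables at $x$ and $y$ tends to zero as $|x-y|\to\infty$, uniformly in $f$. Averaging over large boxes gives
\[
(\Pi F)(w(t,\cdot))=(\Pi\cp_tF)(f)\qquad\text{almost surely.}
\]
By approximation, this holds for all $F\in L^1(\mu)$. Consequently $\|\Pi F\|_1\le\|\cp_tF\|_1$. Replacing $F$ by $F-\cp_uF$, we get
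\begin{equation}\label{pieq}
\|\Pi F-\Pi\cp_uF\|_1\le\|\cp_tF-\cp_{t+u}F\|_1.
\end{equation}

Now let $f'$ be obtained by growing $f$ for time $u$ with an independent set of clocks. Given $f$, the surface $h_{f'}(t,\cdot)$ has the law of $h_f(t+u,\cdot)$. The difference $h_{f'}(t,0)-h_f(t,0)$ is nonnegative and has mean $ur_0$, and both recentered surfaces have law $\mu$. As before, Theorem \ref{syncthm} shows that the two recentered surfaces agree on any fixed finite set with probability tending to one as $t\to\infty$. Hence the right side of \eqref{pieq} tends to zero when $F$ is a bounded function of finitely many coordinates. For such $F$ we get $\Pi F=\Pi\cp_uF$. Integrating over $A$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{localthm}}
In this section, constants may also depend on $A$. For $u\in[0,1]$, let $f_u$ be obtained by growing $f$ for time $u$ with an independent set of clocks. By \eqref{paths}, \eqref{chain} and the Lipschitz assumption, the variables $f_u(z)-f(z)$ are nonnegative and have exponential tails, uniformly in $z$ and $u$. Also,
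\[
0\le h_{f_u}(t,x)-h_f(t,x)\le\max_{|z-x|\le N(t)}\bigl(f_u(z)-f(z)\bigr),
\]
where $N(t)$ is independent of $f_u$ and has mean at most $C(t+1)$. Thus, for all $t\ge0$,
\begin{equation}\label{timeshift}
\ee|h_{f_u}(t,x)-h_f(t,x)|\le C\,\ee\log(N(t)+2)\le C\log(t+2).
\end{equation}
With $u=1$, this bounds the mean of $h_f(t+1,x)-h_f(t,x)$. That difference is at least $j(t,x)$ if the clock at $x$ rings in $(t,t+1]$, an event independent of $j(t,x)$. Hence $\ee j(t,x)\le C\log(t+2)$. For neighbors $x$ and $y$ we have $|h_f(t,x)-h_f(t,y)|\le j(t,x)+j(t,y)$. So for all $x$ and $y$,
\begin{equation}\label{gradbd}
\ee|h_f(t,x)-h_f(t,y)|\le C|x-y|\log(t+2).
\end{equation}

Let $t\ge2$ and $R\ge1$. We compare $h_f$ with one of two processes: $h_{f_u}$, or the process $h^s$ supplied by Lemma \ref{shiftlmm}. Take $|y|\le R$. By \eqref{timeshift}, \eqref{gradbd} and Lemma \ref{shiftlmm}, in either case the range of the four heights at $x$ and $x+y$ has mean at most $CR\log t$. Apply Theorem \ref{syncthm} with $L=t^{\kappa/2}$, use Markov's inequality, and sum over $y$. This gives
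\[
\|\nu^R_{t,x}-\nu^R_{t+u,x}\|_{\mathrm{TV}}+\|\nu^R_{t,x}-\nu^R_{t,x+v}\|_{\mathrm{TV}}\le CR^{d+1}t^{-\kappa/2}\log t
\]
for $u\in[0,1]$ and $|v|=1$. One can pass from $(t,x)$ to $(t',x')$ in at most $3t^a$ such steps. The theorem follows with $a=\kappa/(2d+8)$.

\section{Proofs of Theorems \ref{roughthm} and \ref{syncthm}}\label{roughsec}
We first write the height as a last-passage time with independent binary weights. We then show that it has entropy of order $\log t$, even after conditioning on the optimal path and on all weights off that path.

Fix $t$, $x$ and a random pair of initial surfaces $(f,f')$. Let $\eta=\eta(d)\in(0,1)$ be a small number, to be chosen in Lemma \ref{zerolmm}, and let $n:=\lfloor t/\eta\rfloor$. For $0\le k<n$, \emph{layer} $k$ is the time interval $(t-(k+1)\eta,t-k\eta]$. Thus a backward path visits the layers in increasing order. The \emph{cell} $(k,y)$ is the part of layer $k$ at site $y$. A cell is \emph{active} if it contains one or two rings, and the $2d$ neighboring cells in its layer contain none. Define the \emph{switch} $\sigma(k,y)$ to be $1$ if the cell is active and contains two rings, and $0$ otherwise.

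Let $\ms$ be the $\sigma$-algebra generated by $f$, $f'$, the rings up to time $t-n\eta$, the set of active cells, and the rings in the inactive cells. If we reveal for each cell whether it has no rings, one or two rings, or more, then the cells remain independent and the active set is determined. It follows that given $\ms$, the switches of the active cells are independent, and each equals $1$ with odds $\eta/2$.

Let $\omega_k(y,z)+\sigma(k,y)$ be the best score of a backward path that crosses layer $k$ from $y$ to $z$, with $\omega_k(y,z)=-\infty$ if there is no such path. Then $\omega_k$ is $\ms$-measurable. Indeed, if $(k,y)$ is active, then $\omega_k(y,z)$ is $1$ for $z=y$, is $0$ for $z\sim y$, and is $-\infty$ otherwise. If $(k,y)$ is inactive, then the path cannot enter an active cell of this layer, because that would require a ring at a neighbor of the active cell.

A \emph{route} is a sequence $\pi=(\pi_0,\dots,\pi_n)$ with $\omega_k(\pi_k,\pi_{k+1})>-\infty$ for all $k$. By \eqref{paths}, $T:=h_f(t,x)$ is the maximum of the \emph{weight}
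\[
\sum_{k=0}^{n-1}\bigl(\omega_k(\pi_k,\pi_{k+1})+\sigma(k,\pi_k)\bigr)+h_f(t-n\eta,\pi_n)
\]
over the finite, $\ms$-measurable set of routes from $x$. To break ties, fix an injection $\iota$ of $\zz\times\zz^d$ into the positive integers, and add $\sum_k3^{-\iota(k,\pi_k)}$ to the weight when comparing routes. The added terms are distinct and smaller than $1/2$. The best route $\gamma$ is then unique, and its weight is $T$. We call it the \emph{geodesic}.

\begin{lmm}\label{zerolmm}
There are $\eta,c_0>0$, depending only on $d$, such that the following holds for every interval $J$ of layers. With probability at least $1-Cn^de^{-c_0|J|}-e^{-n}$, the geodesic visits at least $c_0|J|$ active cells with switch $0$ in the layers of $J$.
\end{lmm}
\begin{proof}
Call such cells good, and let $\lambda:=1/(8d+4)$. Let $Z$ be the number of sites that can be reached from $y$ by crossing layer $k$. If the cell $(k,y)$ is empty, then $Z=1$. The cell is good with probability at most $\eta$, and then $Z=2d+1$. The remaining case has probability $O(\eta^2)$. Moreover, $Z$ is at most $2d+1$ plus $2d$ times the number of chains of length at least two from $y$ in this layer, and that number has mean $O(\eta^2)$. Hence, if $\eta$ is small enough,
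\[
\ee\bigl(Z\lambda^{1\{(k,y)\text{ is good}\}}\bigr)\le e^{-\eta}+\frac\eta4+C\eta^2\le e^{-\eta/2}.
\]
The layers are independent. So the sum of $\lambda^{\text{number of good cells}}$ over all routes that cross $J$ from a given site has mean at most $e^{-\eta|J|/2}$. If $c_0$ is small, Markov's inequality shows that one of these routes has fewer than $c_0|J|$ good cells with probability at most $e^{-c_0|J|}$. By \eqref{chain}, $\gamma$ stays within distance $Cn$ of $x$ with probability at least $1-e^{-n}$. A union bound over the entry site finishes the proof.
\end{proof}

For an interval $I=[a,b)$ of layers, let $\mg_I$ be the $\sigma$-algebra generated by $\ms$, by $\gamma$, and by all switches other than $\sigma(k,\gamma_k)$, $k\in I$. Note that $\mg_J\subseteq\mg_I$ when $I\subseteq J$. Let $\mg:=\mg_{[0,n)}$. We encode the hidden switches by the vector $X=(X_a,\dots,X_b)$ of tail sums,
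\[
X_k:=\sum_{i=k}^{b-1}\sigma(i,\gamma_i).
\]
Then $X_b=0$, and $T-X_a$ is $\mg_I$-measurable. Vectors are ordered coordinatewise.

\begin{lmm}\label{condlmm}
Given $\mg_I$, the law of $X$ is proportional to $(\eta/2)^{X_a}$ on a finite set of integer vectors defined by $X_b=0$ and by inequalities of the form $X_i-X_j\ge c_{ij}$. In particular, increasing functions of $X$ are nonnegatively correlated given $\mg_I$.
\end{lmm}
\begin{proof}
Call a route from $x$ a \emph{detour} if the set of indices at which it differs from $\gamma$ is a nonempty interval. The gain of any route over $\gamma$ is the sum of the gains of the detours that it contains. So $\gamma$ is the geodesic if and only if it beats each of its detours. Once the other data are fixed, beating a detour on the indices $[i,j]$ amounts to a lower bound on the sum of $\sigma(k,\gamma_k)$ over $k\in I\cap[i,j]$. This is an inequality of the stated form. So are the conditions that $X_k-X_{k+1}$ lies in $\{0,1\}$ and vanishes at inactive cells. This proves the first claim.

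The resulting set is closed under coordinatewise maxima and minima. The mass function $p$ satisfies $p(X\vee X')p(X\wedge X')=p(X)p(X')$. The FKG inequality~\cite{fkg} says that on a finite distributive lattice, this condition (even with $\ge$) makes increasing functions nonnegatively correlated.
\end{proof}

\begin{lmm}\label{monolmm}
Let $I=[a,b)$. Consider two configurations with the same $\mg_I$-data, and thus the same geodesic $\gamma$, whose tail sums satisfy $X^-\le X^+$. Take $r\ge b$, and replace the switches in the layers $k\ge r$ by the same new values in both. If the new geodesic of the first configuration begins with $\gamma_0,\dots,\gamma_b$, then it is also the new geodesic of the second.
\end{lmm}
\begin{proof}
Let $\tilde\gamma$ be the new geodesic of the first configuration. Consider a detour from $\tilde\gamma$ on the indices $[i,j]$. If $j<b$, then the comparison involves only $\gamma_0,\dots,\gamma_b$ and the layers $k<b$. The detour loses in the second configuration, because the same detour from $\gamma$ lost there before the replacement. If $j\ge b$, then $I\cap[i,j]$ is a final segment of $I$, possibly empty. Since $X^-\le X^+$, the advantage of $\tilde\gamma$ over the detour is at least as large in the second configuration as in the first.
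\end{proof}

\begin{lmm}\label{concavelmm}
If the conditional law of $T$ given $\mg$ has entropy $H$, then its largest atom is at most $Ce^{-H}$.
\end{lmm}
\begin{proof}
Use Lemma \ref{condlmm} with $I=[0,n)$. Let $V_k$ be the set of admissible vectors with $X_0=k$. The inequalities $X_i-X_j\ge c_{ij}$ are preserved by maxima, minima and the addition of constants. Thus, if $X\in V_{k-1}$ and $X'\in V_{k+1}$, then $(X+1)\wedge X'\in V_k$ and $(X+1)\vee X'\in V_k+1$. The inequality $|A||B|\le|A\vee B||A\wedge B|$ for finite subsets of a distributive lattice~\cite{ad} gives
\[
|V_{k-1}||V_{k+1}|\le|V_k|^2.
\]
Also, if $X\in V_k$ and $X'\in V_{k'}$ with $k'>k$, then $(X+1)\wedge X'\in V_{k+1}$. So the conditional law of $T$ is log-concave and is supported on an interval.

Let $p$ be its largest atom, located at $k_0$, and let $D:=\lceil e/p\rceil$. The atoms at $k_0\pm D$ are at most $p/e$, since otherwise the total mass would exceed one. By log-concavity, the atoms at $k_0\pm i$ are at most $pe^{-\lfloor i/D\rfloor}$. So the conditional mean of $|T-k_0|$ is at most $C/p$. An integer variable with first absolute moment $m$ has entropy at most $\log(C(1+m))$. Therefore $H\le\log(C/p)$.
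\end{proof}

We now bound this entropy from below. Let $n$ be large. Fix an event $B\in\mg$ with $\pp(B)\ge1/n$, and let $\qq:=\pp(\,\cdot\mid B)$. Since $B\in\mg_I$ for every $I$, conditional laws given $\mg_I$ are the same under $\qq$ as under $\pp$. Define $H(I)$ to be the conditional entropy of $T$ given $\mg_I$, averaged under $\qq$. Then $H(I)$ increases with $I$, and $0\le H(I)\le\log(n+1)$.

We need a second quantity, which measures how predictable the geodesic is. Let $\mf_s$ be generated by $\ms$ and the switches in the layers $k<s$. For $r\le s\le n$, let
\[
q_\pi(s):=\pp\bigl(\{(\gamma_0,\dots,\gamma_r)=\pi\}\cap B\mid\mf_s\bigr),\qquad q(r,s):=q_{(\gamma_0,\dots,\gamma_r)}(s),
\]
and let $\phi(r,s):=-\ee_\qq\log q(r,s)$. For integers $\ell\ge1$ and $2\ell\le s\le n-2\ell$, define
\begin{align*}
F&:=\log q(s,s+\ell)-\log q(s-2\ell,s-\ell),\\
M(s,\ell)&:=\phi(s,s+\ell)+\phi(s-2\ell,s-\ell)-2\phi(s-2\ell,s+\ell)+2.
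\end{align*}

\begin{lmm}\label{postlmm}
We have $0\le\phi(r,s)\le C\log n$. Moreover, $M(s,\ell)\ge2$ and $\ee_\qq|F|\le M(s,\ell)$.
\end{lmm}
\begin{proof}
Write
\[
q_\pi(s)=\pp(B\mid\mf_s)\,\qq((\gamma_0,\dots,\gamma_r)=\pi\mid\mf_s).
\]
Since $\ee_\qq(1/\pp(B\mid\mf_s))\le1/\pp(B)\le n$, the first factor contributes at most $\log n$ to $\phi(r,s)$. The second contributes the conditional entropy of $(\gamma_0,\dots,\gamma_r)$ given $\mf_s$. This initial segment is the best route from $x$ to $\gamma_r$, so it is determined by $\gamma_r$ and $\mf_s$. By \eqref{chain}, $\ee_\qq|\gamma_r-x|\le Cn^2$. Hence $\gamma_r$ has entropy at most $C\log n$. This proves the first claim.

Next, write $F=F_1+F_2$, where
\[
F_1:=\log\frac{q(s,s+\ell)}{q(s-2\ell,s+\ell)},\qquad F_2:=\log\frac{q(s-2\ell,s+\ell)}{q(s-2\ell,s-\ell)}.
\]
Clearly $F_1\le0$. Summing over the possible segments $\pi=(\gamma_0,\dots,\gamma_{s-2\ell})$ gives
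\[
\ee_\qq e^{-F_2}\le\frac1{\pp(B)}\,\ee\sum_\pi q_\pi(s-\ell)=1.
\]
Thus $\ee_\qq F_2\ge0$, and the negative part of $F_2$ has mean at most $1$. Both remaining claims follow, since $M(s,\ell)=-\ee_\qq F_1+\ee_\qq F_2+2$.
\end{proof}

The next lemma is the main step. Its idea is as follows. If $H$ does not grow from one scale to the next, then $T$ can be raised by changing switches in one interval, almost without changing the law of what is seen before a later interval. The change can only increase $q$, so it must leave $q$ almost unchanged. The same continuation then fits both configurations. This raises $T$ without changing the law of the whole configuration, which is impossible.

\begin{lmm}\label{keylmm}
Let $n$ be large, $\ell\ge n^{1/4}$ and $2\ell\le s\le n-2\ell$. Put
\[
I:=[s-\ell,s),\qquad I':=[s+\ell,s+2\ell),\qquad J:=[s-\ell,s+2\ell).
\]
Then $\Delta(s,\ell):=2H(J)-H(I)-H(I')$ is at least $c/M(s,\ell)^2$.
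\end{lmm}
\begin{proof}
Write $M$ and $\Delta$ for $M(s,\ell)$ and $\Delta(s,\ell)$. A configuration $\xi$ consists of the $\ms$-data and the switches.

\emph{Step 1: Quantiles.} Let $\nu$ be the conditional law of $T$ given $\mg_J$. For $\alpha\le1/20$, let $z_-$ and $z_+$ be the least integers at which the distribution function of $\nu$ reaches $\alpha$ and $1-\alpha$. Let $D:=z_+-z_-$. We claim that $\alpha=\alpha(d)>0$ can be chosen so that
\begin{equation}\label{nondeg}
\qq(D=0)\le1/10.
\end{equation}
Let $E$ be the event in Lemma \ref{zerolmm}. Then $\qq(E^c)\le n\,\pp(E^c)\le1/20$ for large $n$. Changing an active switch on $\gamma$ in $J$ from $0$ to $1$ preserves the $\mg_J$-data, increases $T$ by one, and multiplies the conditional probability by $\eta/2$. A configuration in $E$ has at least $c_0|J|$ images under this operation, and any configuration has at most $|J|$ preimages. So
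\[
\nu(k+1)\ge c_1\,\qq(\{T=k\}\cap E\mid\mg_J),\qquad c_1:=c_0\eta/2.
\]
If $D=0$, then $\nu(z_-)\ge1-2\alpha$. Taking $k=z_-$ then gives $\qq(E\mid\mg_J)\le2\alpha+2\alpha/c_1$, which is at most $1/2$ for small $\alpha$. Hence $\qq(D=0)\le2\qq(E^c)$, which proves \eqref{nondeg}.

\emph{Step 2: A monotone coupling.} Let $V$ be an independent uniform variable on $[0,1]$, and put
\[
U:=\sum_{k<T}\nu(k)+V\nu(T).
\]
Then $U$ is uniform and independent of $\mg_J$. By the chain rule and the data processing inequality, the mutual information between $U$ and $\mg_I$ is at most the conditional mutual information between $T$ and $\mg_I$ given $\mg_J$. The latter equals $H(J)-H(I)\le\Delta$. The same holds for $I'$.

Let $\qq^-$ and $\qq^+$ be the laws of the configuration conditioned on $U\le\alpha$ and on $U>1-\alpha$. By Pinsker's inequality,
\begin{equation}\label{tv}
\|\qq^\pm-\qq\|_{\mathrm{TV}}\le\ve\quad\text{on }\mg_I,\text{ and also on }\mg_{I'},
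\end{equation}
for any $\ve>\sqrt\Delta/\alpha$. Put $\delta:=\sqrt{M\ve}$. It suffices to prove that $\delta\ge1/200$. We may assume that $\ve\le1$, so that $\ve\le\delta$.

Given $\mg_I$, the conditional probability of $\{U\le\alpha\}$ is a decreasing function of the vector $X$ of tail sums in $I$, and that of $\{U>1-\alpha\}$ is an increasing function. By Lemma \ref{condlmm}, the conditional law of $X$ under $\qq^-$ is stochastically below its law under $\qq$, which is below its law under $\qq^+$. Stochastically ordered laws on a finite partially ordered set have an ordered coupling~\cite{strassen}. Using \eqref{tv} to couple the $\mg_I$-data first, we obtain configurations $\xi^\pm$ with laws $\qq^\pm$, and an event $G$ of probability at least $1-2\ve$ on which they have the same $\mg_I$-data and $X^-\le X^+$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation in this coupling and its extension below.

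We have $T\le z_-$ almost surely under $\qq^-$, and $T\ge z_+$ almost surely under $\qq^+$. Hence
\begin{equation}\label{gap}
T(\xi^+)-T(\xi^-)\ge D(\xi^+)\qquad\text{on }G.
\end{equation}

\emph{Step 3: The two configurations admit nearly the same continuations.} Let $\mh$ be generated by $\mf_{s+\ell}$ and $\gamma_0,\dots,\gamma_s$. Then $\mh\subseteq\mg_{I'}$, and $F$ is $\mh$-measurable. A \emph{continuation} of $\xi$ is an assignment of the active switches in the layers $k\ge s+\ell$ such that the resulting configuration lies in $B$ and has the same $\gamma_0,\dots,\gamma_s$ as $\xi$. Under the product law of these switches, the set of continuations has probability $q(s,s+\ell)$. Under $\qq$, their conditional law given $\mh$ is the product law conditioned on this set.

Let $A^\pm$ be the sets of continuations of $\xi^\pm$, let $q^\pm$ be their probabilities, and let $F^\pm:=F(\xi^\pm)$. On $G$, Lemma \ref{monolmm} shows that any element of $A^-$ produces the same geodesic in both configurations. The resulting configurations differ only on that geodesic, and $B\in\mg$. So $A^-\subseteq A^+$. The second term in the definition of $F$ is the same for $\xi^-$ and $\xi^+$ on $G$. Thus
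\[
F^+-F^-=\log(q^+/q^-)\ge1-q^-/q^+\ge0\qquad\text{on }G.
\]
Let $\psi$ be truncation to the interval $[-K,K]$. By \eqref{tv} for $\mg_{I'}$, we have $\mathbf E(\psi(F^+)-\psi(F^-))\le4K\ve$. The event $G^c$ contributes at least $-4K\ve$ to this expectation. Also, $\mathbf P(|F^\pm|>K)\le M/K+\ve$ by Lemma \ref{postlmm}. Taking $K=\sqrt{M/\ve}$, we get
\begin{equation}\label{ratio}
\mathbf E\bigl((1-q^-/q^+)1_G\bigr)\le8K\ve+2M/K+2\ve\le12\delta.
\end{equation}

\emph{Step 4: Resampling.} Given $(\xi^-,\xi^+)$, draw $\zeta^+$ from the product law conditioned on $A^+$. Let $\tilde G:=G\cap\{\zeta^+\in A^-\}$. On $\tilde G$, set $\zeta^-=\zeta^+$. Otherwise, draw $\zeta^-$ independently from the product law conditioned on $A^-$. Since $A^-\subseteq A^+$ on $G$, the conditional law of $\zeta^-$ given $(\xi^-,\xi^+)$ is always the product law conditioned on $A^-$.

Let $\tilde\xi^\pm$ be $\xi^\pm$ with the continuation $\zeta^\pm$. Each is obtained from the $\mh$-data of $\xi^\pm$ by sampling from $\qq(\,\cdot\mid\mh)$. By \eqref{tv}, the law of the \emph{entire} configuration $\tilde\xi^\pm$ is within $\ve$ of $\qq$ in total variation. By \eqref{ratio}, $\mathbf P(\tilde G^c)\le14\delta$. On $\tilde G$, the two new configurations have the same $\mg_J$-data, and \eqref{gap} gives
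\begin{equation}\label{newgap}
T(\tilde\xi^+)-T(\tilde\xi^-)=T(\xi^+)-T(\xi^-)\ge D(\xi^+).
\end{equation}

If $\xi^+$ had law $\qq$, then $\xi^+$ and $\tilde\xi^+$ would be exchangeable. Moreover, $D(\xi^+)$ and the conditional law of $\tilde\xi^+$ depend only on the $\mg_{I'}$-data of $\xi^+$. So \eqref{tv} gives
\[
\mathbf P(D(\tilde\xi^+)\le D(\xi^+))\ge1/2-\ve.
\]
Combine this with \eqref{nondeg} and the bound $\qq(T\notin[z_-,z_+])\le2\alpha\le1/10$. With probability at least $3/10-17\delta$, the event $\tilde G$ occurs and
\begin{equation}\label{goodevent}
1\le D(\tilde\xi^+)\le D(\xi^+),\qquad z_-(\tilde\xi^-)\le T(\tilde\xi^-)\le z_+(\tilde\xi^-).
\end{equation}

Consider the function $\chi:=1_{\{T\ge z_+\}}+1_{\{T>z_+\}}$ of the configuration. By \eqref{newgap}, $\chi(\tilde\xi^+)\ge\chi(\tilde\xi^-)$ on $\tilde G$. If \eqref{goodevent} also holds, then $T(\tilde\xi^-)\le z_+\le T(\tilde\xi^+)$ with at least one strict inequality, so $\chi(\tilde\xi^+)\ge\chi(\tilde\xi^-)+1$. Since $0\le\chi\le2$, and the laws of $\tilde\xi^+$ and $\tilde\xi^-$ are within $2\ve$ of each other,
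\[
4\delta\ge\mathbf E\bigl(\chi(\tilde\xi^+)-\chi(\tilde\xi^-)\bigr)\ge\frac3{10}-17\delta-28\delta.
\]
This gives $\delta\ge1/200$, as required.
\end{proof}

Summing over scales yields the estimate on which both theorems rest.

\begin{lmm}\label{atomlmm}
There is a $\kappa=\kappa(d)\in(0,1)$ such that for $t\ge1$,
\[
\ee\max_k\pp(T=k\mid\mg)\le Ct^{-\kappa}.
\]
\end{lmm}
\begin{proof}
We may assume that $n$ is large. Keep $B$ and $\qq$ as above. Let $\langle\cdot\rangle$ denote the average over integers $s\in[n/3,2n/3]$, and put
\[
\bar H(\ell):=\langle H([s,s+\ell))\rangle,\qquad\bar\phi(\ell):=\langle\phi(s,s+\ell)\rangle.
\]
Let $\ell$ range over the powers of $3$ in $[n^{1/4},n^{1/2}]$. There are at least $c\log n$ of these. Since $H$ and $\phi$ take values in $[0,C\log n]$, a shift of $s$ by at most $2\ell$ changes the averages by $O(n^{-1/2}\log n)$. Up to errors of this size,
\[
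\langle\Delta(s,\ell)\rangle=2\bar H(3\ell)-2\bar H(\ell),\qquad\langle M(s,\ell)\rangle=2\bar\phi(\ell)-2\bar\phi(3\ell)+2.
\]
The second identity telescopes, and shows that the average of $M(s,\ell)$ over $s$ and $\ell$ is at most $C$. By Lemma \ref{keylmm} and Jensen's inequality, the average of $\Delta(s,\ell)$ is at least $c$. The first identity also telescopes. By the monotonicity of $H$, we conclude that
\[
H([0,n))\ge\kappa\log n
\]
for some $\kappa\in(0,1)$. Neither $\kappa$ nor the required size of $n$ depends on $B$.

Now consider the event that the conditional law of $T$ given $\mg$ has entropy less than $\kappa\log n$. It belongs to $\mg$. If its probability were at least $1/n$, we could take it as $B$ and contradict the last display. By Lemma \ref{concavelmm}, the expectation in the statement is therefore at most $1/n+Cn^{-\kappa}$.
\end{proof}

Let $\gamma'$ be the geodesic from a site $y$ for the initial surface $f'$. We say that $\gamma$ and $\gamma'$ \emph{meet} if $\gamma_i=\gamma'_i$ for some $i$.

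\begin{lmm}\label{meetlmm}
For $t\ge1$ and every integer $k$,
\[
\pp\bigl(\gamma\text{ and }\gamma'\text{ do not meet},\ h_f(t,x)-h_{f'}(t,y)=k\bigr)\le Ct^{-\kappa}.
\]
\end{lmm}
\begin{proof}
Let $T'$ be the largest weight, for the initial surface $f'$, of a route from $y$ that does not meet $\gamma$, with $T'=-\infty$ if there is none. Such routes use no switch on $\gamma$, so $T'$ is $\mg$-measurable. On the event in question, $T=T'+k$. Apply Lemma \ref{atomlmm}.
\end{proof}

We can now prove Theorem \ref{roughthm}. Lemma \ref{atomlmm} gives \eqref{rough1}. For \eqref{rough2}, let $u:=\min\{t,|x-y|/(24d+12)\}$. We may assume that $u\ge1$. Apply Lemma \ref{meetlmm} on the time interval $[t-u,t]$, with both initial surfaces equal to $h_f(t-u,\cdot)$. If the geodesics from $x$ and $y$ meet, then one of them travels a distance of at least $|x-y|/2$. By \eqref{chain}, this has probability at most $2e^{-|x-y|/4}$. This proves \eqref{rough2}.

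For Theorem \ref{syncthm}, suppose that the geodesic for $(x,f)$ meets the geodesic for $(y,f')$. Exchanging their parts after a meeting point gives
\[
h'(t,x)+h(t,y)\ge h(t,x)+h'(t,y).
\]
If the geodesic for $(y,f)$ meets the one for $(x,f')$, then we get the opposite inequality. So if $h(t,x)-h(t,y)\ne h'(t,x)-h'(t,y)$, then one of the two pairs fails to meet. If also $W\le L$, then the two heights belonging to that pair differ by at most $L$. Summing the bound of Lemma \ref{meetlmm} over $|k|\le L$, for each pair, completes the proof.

\section{Proof of Theorem \ref{onedthm}}
Let $\mu$ and $\mu'$ be integrable stationary measures in dimension one. By Theorem \ref{mainthm}, both are translation invariant. By the ergodic theorem, the limit $\rho$ exists almost surely and in $L^1$. Suppose that it has the same law under both measures, and put
\[
\ve_k:=\ee_\mu|g(k)/k-\rho|+\ee_{\mu'}|g(k)/k-\rho|,
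\]
so that $\ve_k\to0$ as $k\to\infty$.

Draw $f$ from $\mu$ and $f'$ from $\mu'$ with a common value of $\rho$, independently given that value. Grow them with the same clocks. The joint law of the two gradients is translation invariant. By \eqref{comp}, the expected growth by time $t$ is finite and the same at all sites, so the slopes do not change with time. The difference $\delta$ of the two recentered surfaces therefore satisfies
\begin{equation}\label{sublinear}
\ee|\delta(k)|\le k\ve_k
\end{equation}
at all times. The pair of recentered surfaces is a Feller process, by \eqref{paths} and \eqref{chain}, and its marginal laws do not change. So its time-averaged laws have a weak limit point, which is a stationary and translation invariant coupling of $\mu$ and $\mu'$. By Fatou's lemma, \eqref{sublinear} holds for this coupling. We work with it from now on.

A ring at $x$ replaces the height difference $\delta(x)$ by a number between the minimum and the maximum of $\delta(x-1)$, $\delta(x)$ and $\delta(x+1)$. Consequently, it cannot increase
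\[
|\delta(x)-\delta(x-1)|+|\delta(x+1)-\delta(x)|.
\]
Let $Y_x\ge0$ be the decrease that it would cause. All jumps of the gradient are integrable. By translation invariance, the rate of change of $\ee|\delta(1)-\delta(0)|$ is $-\ee Y_0$. By stationarity this rate is zero, and so $Y_x=0$ for all $x$ almost surely. Any prescribed finite sequence of rings occurs in a unit of time, with no other rings nearby, with positive probability and independently of the current state. Using stationarity again, we see that almost surely no finite sequence of rings decreases the total variation of $\delta$.

Take any $a<b$. Apply one ring at $a$, and let $z$ be the new height difference there. In both surfaces, the column at $a$ is now at least as high as its neighbors. Further rings at $a$ raise both columns by one and leave $z$ unchanged. Apply enough of them that in both surfaces this column is strictly higher than all columns in $[a+1,b]$. Then apply rings at $a+1,\dots,b-1$, in this order. Each copies the height at $a$, so the height difference becomes $z$ on all of $[a,b-1]$. Since the total variation has not decreased, the sequence $z,\delta(a+1),\dots,\delta(b)$ must have been monotone.

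As $a$ and $b$ were arbitrary, $\delta$ is almost surely monotone on $\zz$. By translation invariance and \eqref{sublinear},
\[
k\,\ee|\delta(1)-\delta(0)|=\ee|\delta(k)|\le k\ve_k.
\]
Letting $k\to\infty$ shows that $\delta$ vanishes identically. Hence $\mu=\mu'$.

\end{document}
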